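\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}
\newcommand{\mK}{\overline{K}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\scal}[2]{\langle #1, #2 \rangle}
\newcommand{\spinc}{spin$^c$}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\tb}{tb}

\begin{document}

\title{Slice knots detect exotic closed four-manifolds}
\author{Claude}
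\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit homeomorphic closed four-manifolds $X$ and $X'$ and a knot that bounds a smooth disk in $X\setminus \mathring B^4$, but does not bound one in $X'\setminus \mathring B^4$ in any homology class. This answers a question of Manolescu, Marengon and Piccirillo, who obtained such examples for null-homologous disks. One of our pairs has fundamental group $\Z/2$ and $b_2=1$. In another, every knot is slice in $X$, while the trefoil is not slice in $X'$. Every knot that is not algebraically slice distinguishes some pair. We also extend their relative adjunction inequality to disks and to all essential surfaces of non-negative self-intersection.
\end{abstract}
\maketitle

\section{Introduction}

A basic way to compare smooth four-manifolds is to ask which surfaces they contain. For a closed four-manifold $X$, write $X^\circ=X\setminus \mathring B^4$. A knot $K\subset S^3=\partial X^\circ$ is \emph{slice in $X$} if it bounds a smooth disk in $X^\circ$, and \emph{H-slice in $X$} if the disk can be chosen null-homologous. An old proposal for detecting exotic smooth structures is to find a knot that is slice in one manifold and not in a homeomorphic one.

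Manolescu, Marengon and Piccirillo carried this out for H-sliceness \cite[Corollary 1.4]{MMP}: the right-handed trefoil is H-slice in $\#3\CP\#20\bCP$ and not in $K3\#\bCP$. It is, however, slice in both. They asked whether the restriction on the homology class can be removed \cite[Question 6.2]{MMP}; the question is repeated in the survey \cite[Question 7.5]{Man}. The difficulty is that all classes must be excluded at once, and adjunction inequalities say little about disks of very negative self-intersection. The closest earlier result is due to Lidman and Piccirillo \cite{LP}. They used slicing to distinguish two closed manifolds with the same cohomology ring, but did not show that these are homeomorphic; see \cite{Wue, Bay} for later work on such candidates.

The main purpose of this paper is to answer the question affirmatively. Let $Z$ be the quotient of $S^2\times S^2$ by the product of the antipodal maps. Stipsicz and Szab\'o \cite{SS} constructed infinitely many exotic copies of $Z\#\bCP$, a manifold with $\pi_1=\Z/2$ and $b_2=1$.

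\begin{theorem}\label{thm:definite}
There exist homeomorphic closed four-manifolds $X$ and $X'$ and a knot $K$ that is slice in $X$ but not in $X'$. One can take $X=Z\#\bCP$, any of the Stipsicz--Szab\'o manifolds as $X'$, and a seven-fold iterated twisted Mazur satellite of the unknot as $K$.
\end{theorem}

The proof follows the plan of Yasuhara's work on $\CP$ \cite{Yas}: signatures exclude every homology class except a generator. The knot is designed so that the remaining class contradicts the minimality of the universal cover of $X'$.

If infinite fundamental groups are allowed, the gap between the two sets of slice knots can be much larger. Below, $\tau$ and $\varepsilon$ are the concordance invariants from knot Floer homology.

\begin{theorem}\label{thm:extreme}
There exist homeomorphic closed four-manifolds $X$ and $X'$ such that:
\begin{enumerate}[(a)]
\item every knot is slice in $X$, and both trefoils are H-slice in $X$;
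\item every slice disk in $X'$ is null-homologous, and its boundary has $\tau=\varepsilon=0$.
\end{enumerate}
In particular, the trefoil is H-slice in $X$ and is not even slice in $X'$.
\end{theorem}

Thus one pair is distinguished by all knots with $\varepsilon\neq0$. Letting the pair depend on the knot, we also reach every knot that is obstructed from being slice by the solvable filtration of Cochran, Orr and Teichner \cite{COT}.

\begin{theorem}\label{thm:solvable}
Let $K$ be a knot that is not $(n)$-solvable for some $n$; for example, a knot that is not algebraically slice. Then there exist homeomorphic closed four-manifolds $X$ and $X'$ such that $K$ is slice in $X$ but not in $X'$.
\end{theorem}

For these two theorems we apply the $W$-modifications of Akbulut and Yasui \cite{AY} twice, once for each orientation. The two resulting instances of the Hedden--Raoux inequality \cite{HR} have opposite knot terms, so their sum constrains the slice disks of all knots simultaneously. We then close up the manifold with the Davis reflection trick \cite{Dav}. That trick was first used to build exotic manifolds by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. The use of Stein structures and corks to exclude all knot traces from a homology class goes back to Hayden and Piccirillo \cite{HP}.

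In a different direction, we strengthen the relative adjunction inequality \cite[Theorem 1.1]{MMP}. Let $\Phi_{X,\s}$ be the Ozsv\'ath--Szab\'o mixed invariant, call $\s$ \emph{basic} if $\Phi_{X,\s}\neq0$, and let $\nu^+$ be the Hom--Wu invariant \cite{HW}.

\begin{theorem}\label{thm:adj}
Let $X$ be a closed four-manifold with $b_2^+(X)>1$, let $\Sigma\subset X^\circ$ be a surface of genus $g\geq0$ with boundary a knot $K$, and let $\s$ be basic. Then either
\begin{equation}\label{eq:adj}
\scal{c_1(\s)}{[\Sigma]}+[\Sigma]^2\leq 2g-2+2\nu^+(\mK),
\end{equation}
or $\s+\PD[\Sigma]$ is also basic. In particular, \eqref{eq:adj} holds whenever
\begin{enumerate}[(a)]
\item $[\Sigma]^2\geq0$ and $[\Sigma]$ is not torsion; or
\item $g+\nu^+(\mK)>0$ and $\s$ has maximal formal dimension among the basic \spinc{} structures.
\end{enumerate}
\end{theorem}

In \cite{MMP}, inequality \eqref{eq:adj} requires $g>0$, together with either $[\Sigma]^2\geq2\nu^+(\mK)$ or simple type. Related Seiberg--Witten bounds, for $b_2^+\equiv3\pmod 4$, appear in \cite{IMT, Bar}. Removing all hypotheses on $[\Sigma]$ and $\s$ would prove a simple type conjecture; see Remark~\ref{rem:simple}.

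\begin{remark}
Unlike the pair in \cite[Corollary 1.4]{MMP}, our pairs are not simply connected, and we have not been able to find simply connected ones. Exotic homotopy four-spheres have recently been announced by OpenAI, based on skein lasagna modules; see the account in \cite{Hom4}. We have not examined whether those can be detected by slicing. Nothing here depends on that announcement, and the knots that distinguish our pairs are not slice in any homotopy sphere.
\end{remark}

\subsection{Conventions}
Manifolds and surfaces are smooth, connected and oriented, and embeddings of four-manifolds preserve orientation. A bar denotes the reversed orientation or the mirror knot, and $U$ is the unknot except in Section~\ref{sec:adj}. The right-handed trefoil has signature $-2$. Heegaard Floer groups have coefficients in $\F_2$.

\subsection{Organization of the paper}
Section~\ref{sec:slice} collects facts about slice disks and the Mazur pattern. In Section~\ref{sec:definite} we prove Theorem~\ref{thm:definite}. Theorems~\ref{thm:extreme} and~\ref{thm:solvable} are proved in Section~\ref{sec:stein}, and Theorem~\ref{thm:adj} in Section~\ref{sec:adj}. We end with some questions in Section~\ref{sec:open}.

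\section{Slice disks and satellites}\label{sec:slice}

\subsection{Slice disks}
We will need sliceness in four-manifolds $V$ that are not closed. Let $V^\circ$ be the complement of an open ball in the interior of $V$, and regard $K$ as lying in the new boundary component. The definitions are then the same as before. Coning off a slice disk $\Delta$ in the ball gives its class $[\Delta]\in H_2(V)$. In $\overline V$, the same disk slices $\mK$ and has the opposite self-intersection.

The ball and a tubular neighborhood of $\Delta$ together form the trace $X_n(\mK)$, where $n=[\Delta]^2$. Conversely, $K$ is slice in $X_n(\mK)$. A trace is simply connected, so it lifts to every covering space of $V$. The lifts of $\Delta$ are disjoint slice disks for $K$, with the same self-intersection as $\Delta$.

The next lemma is the usual blow-up construction; see \cite[Examples 2.3 and 2.4]{MMP}.

\begin{lemma}\label{lem:twist}
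A knot obtained from the unknot by one right-handed full twist on a collection of strands is slice in $\bCP$. A knot that can be unknotted by changing $k$ positive crossings is H-slice in $\#^k\CP$.
\end{lemma}

We write $\sigma_K(\omega)$ for the Levine--Tristram signature. It is even when $\omega$ has prime power order.

\begin{theorem}[Viro \cite{Vir}, Gilmer \cite{Gil}; see {\cite[Theorem 3.6]{MMP}}]\label{thm:VG}
Let $Y$ be a closed four-manifold with $H_1(Y)=0$, and let $\Delta\subset Y^\circ$ be a slice disk for $K$. If $[\Delta]$ is divisible by a prime $p$, then for $0<r<p$ we have
\[
\left|\sigma_K(e^{2\pi i r/p})+\sigma(Y)-\frac{2r(p-r)}{p^2}[\Delta]^2\right|\leq b_2(Y).
\]
\end{theorem}

\subsection{The Mazur pattern}
Let $Q\subset S^1\times D^2$ be the Mazur pattern, with the chirality of \cite{CFHH, Lev}. Let $Q_n$ be the result of giving the solid torus $n$ right-handed full twists. We use the following known facts.
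\begin{enumerate}[(Q1)]
\item $Q$ has winding number one, and $Q(U)=U$.
\item Changing one positive crossing, in the clasp, turns $Q$ into the core of the solid torus.
\item $Q$ has a Legendrian representative in $J^1(S^1)$ with $\tb=2$ \cite{CFHH}.
\item $Q_{-1}(U)$ is the knot $5_2$ \cite{PW}, which has determinant $7$.
\end{enumerate}

\begin{lemma}\label{lem:Q1}
The knot $J=Q_1(U)$ has $\sigma_J(-1)=-2$, and $\sigma_J(\omega)\in\{0,-2\}$ for every $\omega$ of prime order.
\end{lemma}

\begin{proof}
By (Q2) and Lemma~\ref{lem:twist}, $J$ is H-slice in $\CP$. Theorem~\ref{thm:VG} then gives $\sigma_J(\omega)\in\{0,-2\}$.

Let $L$ be the union of $Q(U)$ and the axis of the solid torus. Twisting preserves the exterior of $L$, and changes the meridian of the axis by longitudes. The linking number is one, so the Torres formula shows that the Alexander polynomial of $Q_n(U)$ is $\Delta_L(t,t^{\pm n})$, up to units. Hence the determinant of $Q_n(U)$ depends only on the parity of $n$, and $\det J=7$ by (Q4). A knot whose determinant is $3$ modulo $4$ has signature $2$ modulo $4$ \cite{Mur}. Therefore $\sigma_J(-1)=-2$.
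\end{proof}

\section{A definite example}\label{sec:definite}

\subsection{The knot}
Throughout this section, let $P=Q_1$, and let $K=P^7(U)$ be the seven-fold iterated satellite.

\begin{proposition}\label{prop:knot}
The knot $K$ has the following properties.
\begin{enumerate}[(a)]
\item It is slice in $\bCP$.
\item It is H-slice in $\#^7\CP$.
\item $\sigma_K(-1)=-14$, and $\sigma_K(\omega)\in\{0,-14\}$ for every $\omega$ of prime order.
\end{enumerate}
\end{proposition}

\begin{proof}
A right-handed full twist of the solid torus turns $Q$ into $P$. Since the winding number is one, it also adds one to the framing of a neighborhood of $Q$. Thus, for any pattern $R$, it turns the composite pattern $Q\circ R$ into $P\circ R_1$, where $R_1$ is $R$ with one twist. By induction it turns $Q^7$ into $P^7$. We have $Q^7(U)=U$ by (Q1), so (a) follows from Lemma~\ref{lem:twist}.

By (Q2), changing one positive crossing turns $P(J)$ into $J$, for any knot $J$. Seven such changes unknot $K$, which gives (b).

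For a pattern of winding number one, the satellite formula \cite{Lit} reads $\sigma_{P(J)}(\omega)=\sigma_{P(U)}(\omega)+\sigma_J(\omega)$. So $\sigma_K(\omega)=7\sigma_{P(U)}(\omega)$, and (c) follows from Lemma~\ref{lem:Q1}.
\end{proof}

\subsection{Topological obstructions}

\begin{lemma}\label{lem:degree}
Let $X'$ be a closed, negative definite four-manifold with $\pi_1=\Z/2$ and $b_2=1$. Every slice disk $\Delta$ for $K$ in $X'$ has $[\Delta]^2=-1$.
\end{lemma}

\begin{proof}
Write $[\Delta]=de+t$, where $e^2=-1$, the class $t$ is torsion, and $d\geq0$. The universal cover $Y$ of $X'$ has $\chi(Y)=6$ and $\sigma(Y)=-2$, so $b_2(Y)=4$.

The disk lifts to two disjoint disks $\Delta_1$ and $\Delta_2$, each of square $-d^2$. The class $[\Delta_1]+[\Delta_2]$ is the transfer of $[\Delta]$. It is divisible by $d$, because $H_2(Y)$ is torsion-free. Join the two balls by a tube and the two disks by a band. We obtain a slice disk for $K\#K$ in this class, of square $-2d^2$.

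Suppose $d\neq1$. Let $p$ be a prime dividing $d$, taking $p=2$ when $d$ is even (including $d=0$). Set
\[
r=\lfloor p/2\rfloor,\qquad \omega=e^{2\pi i r/p},\qquad q=r(p-r)(d/p)^2\in\Z.
\]
Theorem~\ref{thm:VG} gives $|2\sigma_K(\omega)-2+4q|\leq4$. Since $\sigma_K(\omega)$ is even, this means
\[
\sigma_K(\omega)+2q\in\{0,2\}.
\]

If $d$ is even, then $\sigma_K(\omega)=-14$. So $q=(d/2)^2\in\{7,8\}$, which is impossible.

If $d$ is odd, Proposition~\ref{prop:knot}(c) gives $q\in\{0,1,7,8\}$. In this case $q=\frac{p^2-1}{4p^2}d^2$. This equals $2$ for $d=3$, equals $6$ for $d=5$, and is at least $\frac29\cdot49>8$ for $d\geq7$. We again have a contradiction.
\end{proof}

\subsection{The remaining class}
Let $M$ be a simply connected closed four-manifold with $b_2^+=1$. We identify homology and cohomology by duality. Given a real class $h$ with $h^2>0$ and a characteristic class $c$ with $c\cdot h\neq0$, let $SW_{M,h}(c)$ be the Seiberg--Witten invariant in the chamber of small perturbations at the period point $h$.

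We use the blow-up formula \cite{FS, OSThom}. Suppose $M=M'\#\bCP$, with exceptional class $E$, and that $h$ and $c$ come from $M'$. Then
\begin{equation}\label{eq:blowup}
SW_{M,h}(c+jE)=\pm SW_{M',h}(c)
\end{equation}
for $j=\pm1$, and more generally for every odd $j$ such that $c+jE$ has non-negative formal dimension.

When $b_2^-(M)\leq9$, the invariant is independent of $h$ up to sign. We then write it as $SW_M$, and call the classes in its support \emph{basic}.

\begin{theorem}[Stipsicz--Szab\'o {\cite[Theorem 1.3 and Section 4]{SS}}]\label{thm:SS}
There are infinitely many pairwise non-diffeomorphic manifolds $X'$, homeomorphic to $Z\#\bCP$, whose universal covers $Y$ have the following property:
\begin{itemize}
\item[$(*)$] $Y$ has a Seiberg--Witten basic class, and no two basic classes of $Y$ differ by a class of square $-4$.
\end{itemize}
\end{theorem}

Here $b_2^+(Y)=1$ and $b_2^-(Y)=3$. Property $(*)$ is the criterion by which irreducibility is established in \cite{SS}.

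\begin{lemma}\label{lem:minimal}
For $Y$ as in Theorem~\ref{thm:SS} and $k\geq0$, the manifold $M=Y\#k\bCP$ contains no embedded sphere of square $-1$ whose class lies in $H_2(Y)$.
\end{lemma}

\begin{proof}
Suppose that $s\in H_2(Y)$ is the class of such a sphere. It determines a second splitting $M=M'\#\bCP$, with $H_2(M')=s^\perp$. Choose $h\in H_2(Y)$ with $h^2>0$ and $h\cdot s=0$, and let $e$ be the sum of the $k$ standard exceptional classes.

Let $\kappa$ be a basic class of $Y$, and write $\kappa=\kappa'+js$, with $\kappa'\cdot s=0$ and $j$ odd. Since $\kappa^2\geq2\chi(Y)+3\sigma(Y)=6$, we have $\kappa'\cdot h=\kappa\cdot h\neq0$.

Applying \eqref{eq:blowup} to the standard splitting gives $SW_{M,h}(\kappa+e)\neq0$. Applying it to the second splitting gives $SW_{M',h}(\kappa'+e)\neq0$, and hence $SW_{M,h}(\kappa'\pm s+e)\neq0$ for both signs. Returning to the standard splitting, we find that $\kappa'+s$ and $\kappa'-s$ are basic classes of $Y$. Their difference has square $-4$, contrary to $(*)$.
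\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:definite}]
By Proposition~\ref{prop:knot}(a), $K$ is slice in $X=Z\#\bCP$. Suppose that it is slice in a manifold $X'$ from Theorem~\ref{thm:SS}. By Lemma~\ref{lem:degree}, the disk lifts to a slice disk $\Delta_1$ in $Y$ of square $-1$.

By Proposition~\ref{prop:knot}(b), the mirror $\mK$ bounds a null-homologous disk in $(\#^7\bCP)^\circ$. The union of the two disks is a sphere in $Y\#7\bCP$ in the class $[\Delta_1]\in H_2(Y)$. This contradicts Lemma~\ref{lem:minimal}.
\end{proof}

\section{Stein domains and the reflection trick}\label{sec:stein}

\subsection{Slice disks in Stein domains}

\begin{proposition}[Hedden--Raoux \cite{HR}]\label{prop:HR}
If $\Delta$ is a slice disk for $K$ in a Stein domain $(S,J)$, then
\[
|\scal{c_1(J)}{[\Delta]}|+[\Delta]^2+2\tau(K)\leq0.
\]
\end{proposition}

\begin{proof}
We explain how this follows from \cite[Theorem 1]{HR}. That theorem concerns a cobordism $(C,\Sigma)$ from $(Y_1,K_1)$ to $(Y_2,K_2)$ between null-homologous knots, and a \spinc{} structure $\tf$ with $\widehat F_{C,\tf}(\alpha)=\beta\neq0$. It states that
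\[
\scal{c_1(\tf)}{[\Sigma]}+[\Sigma]^2+2\bigl(\tau_\beta(K_2)-\tau_\alpha(K_1)\bigr)\leq2g(\Sigma).
\]

Take $C=S^\circ$, viewed as a cobordism from $S^3$ to $\partial S$, with the \spinc{} structure of $J$. The map $\widehat F_{C,\tf}$ is nonzero, because its dual sends the contact class of $\partial S$ to that of $S^3$ \cite[Theorem 4]{Pla}. Tube $\Delta$ to $\partial S$ to get an annulus from the mirror of $K$ to a local unknot $K_2$. Then $\tau_\alpha(K_1)=-\tau(K)$ and $\tau_\beta(K_2)=0$. Using both orientations of $\Delta$ gives the absolute value.
\end{proof}

A \emph{2-handlebody} is a compact four-manifold built from one 0-handle and some 1- and 2-handles. We call it \emph{amply Stein} if it has Stein structures whose first Chern classes span its second rational cohomology. Boundary sums of amply Stein handlebodies are amply Stein, since the Stein structure can be chosen, and conjugated, separately on each summand.

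The second homology of a 2-handlebody is torsion-free. Proposition~\ref{prop:HR} therefore shows that a slice disk in an amply Stein handlebody satisfies
\begin{equation}\label{eq:strict}
[\Delta]^2+2\tau(K)\leq0,\qquad\text{with strict inequality if }[\Delta]\neq0.
\end{equation}

\subsection{Modifying a handlebody}
By a \emph{cork replacement} we mean removing a compact contractible four-manifold from the interior of a four-manifold, and gluing in another one with the same boundary. By Freedman's theorem \cite{Fre}, this preserves the homeomorphism type. The next lemma is a form of the $W$-modifications of \cite{AY}. We include a proof in order to have exactly the statement we need.

\begin{lemma}[Akbulut--Yasui]\label{lem:AY}
For every 2-handlebody $V$ there is a 2-handlebody $V^+$ such that:
\begin{enumerate}[(a)]
\item $V^+$ is amply Stein;
\item $V^+$ embeds in $V$, inducing an isomorphism on $H_2$;
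\item cork replacements turn $V^+$ into a manifold containing $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put the attaching link of the 2-handles in Legendrian standard form \cite{Gom}, with components $L_i$ and framings $f_i$. For each $i$, choose $p_i\geq1$ with $\tb(L_i)+p_i\geq f_i+2$, and add a new 1-handle, with dotted circle $\alpha_i$.

Over this 1-handle run two Legendrian knots, whose fronts lie one above the other and do not meet. The first, $\gamma_i$, is the Mazur pattern with $\tb=2$, from (Q3). The second, $\delta_i$, is the positive braid $\sigma_1\cdots\sigma_{p_i-1}$ on $p_i$ strands, drawn without cusps, so that $\tb(\delta_i)=p_i-1$. If $\alpha_i$ is erased, then $\gamma_i\cup\delta_i$ is a two-component unlink.

Define $V^+$ by attaching $0$-framed 2-handles along the $\gamma_i$, and $f_i$-framed 2-handles along the Legendrian connected sums $L_i\#\delta_i$.

(a) We have $\tb(L_i\#\delta_i)=\tb(L_i)+p_i$. Thus, for every 2-handle, $\tb$ exceeds the framing by at least two. Stabilize each attaching circle until the framing is $\tb-1$; this takes at least one stabilization. Every choice of stabilizations gives a Stein structure, and its Chern class is represented by the cocycle of rotation numbers \cite{Gom}. Changing the sign of one stabilization changes this cocycle by $\pm2$ on one handle and by $0$ on the others. So the Chern classes span $H^2(V^+;\Q)$.

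(b) Attach a $0$-framed 2-handle along a meridian of each $\alpha_i$. It cancels the 1-handle, which erases $\alpha_i$. What remains is the diagram of $V$ together with split $0$-framed unknots $\gamma_i$, which we cancel with 3-handles. This embeds $V^+$ in $V$.

A cellular 2-cycle of $V^+$ consists of a 2-cycle $\sum c_iL_i$ of $V$ together with multiples of the $\gamma_i$, and these multiples are uniquely determined because $\gamma_i$ runs algebraically once over $\alpha_i$. The embedding sends this cycle to $\sum c_iL_i$, so it is an isomorphism on $H_2$.

(c) The knots $\alpha_i$ and $\gamma_i$ are unknots with linking number one. They define a contractible handlebody, and exchanging the dot and the zero is a cork replacement. Make this exchange for every $i$. Omitting the 2-handles along the $\alpha_i$ leaves the diagram of $V$ together with split dotted circles $\gamma_i$. This sub-handlebody contains $V$.
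\end{proof}

Given a 2-handlebody $W_0$, define
\[
W_1=W_0^+,\qquad W=\overline{(\overline{W_1})^+}.
\]
Then $W\subset W_1\subset W_0$, and these inclusions induce isomorphisms on $H_2$. Both $W_1$ and $\overline W$ are amply Stein. Moreover, cork replacements turn $W$ into a manifold containing $W_1$, and further replacements inside that copy of $W_1$ produce a manifold containing $W_0$.

\begin{proposition}\label{prop:thin}
Let $V$ be a boundary sum of copies of $W$ and $\overline W$. If $\Delta$ is a slice disk for a knot $K$ in $V$, then $[\Delta]=0\in H_2(V)$ and $\tau(K)=\varepsilon(K)=0$.
\end{proposition}

\begin{proof}
Enlarge each summand $W$ to $W_1$, and keep the summands $\overline W$. This embeds $V$ in an amply Stein handlebody, inducing an isomorphism on $H_2$. Hence \eqref{eq:strict} holds for $\Delta$.

The manifold $\overline V$ is also a boundary sum of copies of $W$ and $\overline W$. Applying \eqref{eq:strict} to the slice disk for $\mK$ in $\overline V$ gives
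\[
-[\Delta]^2-2\tau(K)\leq0.
\]
So equality holds in \eqref{eq:strict}. It follows that $[\Delta]=0$, and then that $\tau(K)=0$.

Since $[\Delta]^2=0$, two parallel copies of $\Delta$ joined by a half-twisted band form a slice disk in $V$ for either cable $K_{2,\pm1}$. Thus $\tau(K_{2,\pm1})=0$ as well. By Hom's cabling formula \cite{Hom}, $\varepsilon(K)=1$ would give $\tau(K_{2,-1})=-1$, and $\varepsilon(K)=-1$ would give $\tau(K_{2,1})=1$. Therefore $\varepsilon(K)=0$.
\end{proof}

\subsection{Closed manifolds}

\begin{theorem}[Davis \cite{Dav}; see {\cite[Section 3]{DHHRS}}]\label{thm:Davis}
Let $W$ be a compact four-manifold with non-empty connected boundary. There exist a closed four-manifold $X'\supset W$ and a covering $D\to X'$ such that $D$ is an increasing union of open sets, each diffeomorphic to the interior of a boundary sum of copies of $W$ and $\overline W$.
\end{theorem}

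Here $D$ is assembled from copies of $W$ by the right-angled Coxeter group of a flag triangulation of $\partial W$. The manifold $X'$ is the quotient of $D$ by the commutator subgroup, which acts freely and preserves orientation. In \cite{DHHRS} the exhausting sets are identified with boundary sums by PL homeomorphisms; in dimension four, PL homeomorphic smooth manifolds are diffeomorphic.

\begin{theorem}\label{thm:general}
For every 2-handlebody $W_0$ there exist homeomorphic closed four-manifolds $X$ and $X'$ with the following properties.
\begin{enumerate}[(a)]
\item $W_0$ embeds in $X$.
\item Every slice disk in $X'$ is null-homologous. Its boundary has $\tau=\varepsilon=0$, and is H-slice in some boundary sum of copies of $W_0$ and $\overline{W_0}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:Davis} to the manifold $W$ constructed above. Obtain $X$ from $X'$ by performing, inside $W\subset X'$, the cork replacements that produce a copy of $W_0$. Then $X$ is homeomorphic to $X'$ and satisfies (a).

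A slice disk in $X'$ lifts to $D$, together with its ball. By compactness, the lift lies in the interior of a boundary sum $V$ of copies of $W$ and $\overline W$. By Proposition~\ref{prop:thin}, it is null-homologous in $V$, and its boundary has $\tau=\varepsilon=0$. Projecting to $X'$ shows that the original disk is null-homologous. Finally, since $W\subset W_0$, the manifold $V$ embeds in a boundary sum of copies of $W_0$ and $\overline{W_0}$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:extreme}]
Apply Theorem~\ref{thm:general} to $W_0=(\CP\#\bCP)^\circ$. Every knot is slice in $\CP\#\bCP$ \cite{Nor, Suz}, and both trefoils are H-slice there by Lemma~\ref{lem:twist}. The trefoils have $\tau=\pm1$, so they are not slice in $X'$.
\end{proof}

We use the geometric form of the solvable filtration \cite{COT, CHL}. An \emph{$(n)$-solution} for $K$ is a compact spin four-manifold $A$ with boundary $S^3_0(K)$ that satisfies two conditions:
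\begin{itemize}
\item the inclusion of the boundary induces an isomorphism on $H_1$;
\item $H_2(A)$ has a basis of embedded surfaces $F_i, G_i$ with trivial normal bundles, which are disjoint except that $F_i$ meets $G_i$ transversely once, and whose fundamental groups map into the derived subgroup $\pi_1(A)^{(n)}$.
\end{itemize}
A knot is \emph{$(n)$-solvable} if it has an $(n)$-solution. The $(0)$-solvable knots are those of Arf invariant zero, and $(1)$-solvable knots are algebraically slice \cite{COT}. The next proof adapts the standard argument that infection along commutators raises solvability \cite{CHL}.

\begin{lemma}\label{lem:solv}
Suppose $K$ is H-slice in a boundary sum $V$ of copies of $X_0(K)$ and $\overline{X_0(K)}$. Then $K$ is $(n)$-solvable for every $n$.
\end{lemma}

\begin{proof}
The double of $V$ is a closed spin manifold in which $K$ is H-slice. So $K$ has Arf invariant zero \cite{Rob}, and is $(0)$-solvable.

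Suppose that $A$ is an $(n)$-solution for $K$. Close up each summand of $V$ with a suitably oriented copy of $A$. This embeds $V$ in a closed manifold $N$, a connected sum of copies of $X_0(K)\cup\overline A$ with both orientations. By Mayer--Vietoris, $H_1(N)=0$, and the copies of the surfaces $F_i,G_i$ form a basis of $H_2(N)$. In particular, $N$ is spin.

Let $\Delta$ be the null-homologous disk in $V$, and let $B$ be its exterior in $N^\circ$. Then $\partial B=S^3_0(K)$. Since $[\Delta]=0$, the inclusions induce isomorphisms $H_1(\partial B)\cong H_1(B)$ and $H_2(B)\cong H_2(N)$. All the copies of $A$ lie in $B$.

For each copy of $A$, the group $H_1(A)$ is generated by the boundary of the cocore of the corresponding 2-handle of $V$. This cocore meets $\Delta$ algebraically zero times, because $[\Delta]=0\in H_2(V)$. So $H_1(A)\to H_1(B)$ vanishes. Hence $\pi_1(A)$ maps into $\pi_1(B)^{(1)}$, and $\pi_1(A)^{(n)}$ maps into $\pi_1(B)^{(n+1)}$. Thus $B$ is an $(n+1)$-solution for $K$.
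\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
Apply Theorem~\ref{thm:general} to $W_0=X_0(\mK)=\overline{X_0(K)}$. The knot $K$ is slice in $W_0$, and hence in $X$. If it were slice in $X'$, it would be $(n)$-solvable for every $n$ by Lemma~\ref{lem:solv}.
\end{proof}

\section{Adjunction inequalities}\label{sec:adj}

We regard the mixed invariant of \cite{OS4} as an $\F_2[U]$-module map
\[
\Phi_{X,\s}\colon \F_2[U]\otimes\Lambda^*(H_1(X)/\mathrm{Tors})\to \HF^+(S^3).
\]
Only finitely many \spinc{} structures are basic \cite{OS4}. The formal dimension of $\s$ is $d(\s)=\frac14(c_1(\s)^2-2\chi(X)-3\sigma(X))$. Let $\mathbf 1$ denote the bottom generator of $\HF^+(S^3)$.

We need two known facts. The first is the adjunction relation \cite[Theorem 3.1]{OSsymp}, \cite[Theorem 1.5]{Zem}. Suppose a cobordism $C$ contains a closed surface $S$ of genus $g\geq0$, and that $\scal{c_1(\tf)}{[S]}+[S]^2=2g$. Then there is an element $\xi\in\F_2[U]\otimes\Lambda^*H_1(S)$ with
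\begin{equation}\label{eq:relation}
F^+_{C,\tf}(-)=F^+_{C,\tf+\PD[S]}(\xi\otimes-).
\end{equation}

The second comes from the proof of \cite[Theorem 1.1]{MMP}. For $n>0$, let $H$ be the 2-handle cobordism from $S^3$ to $S^3_{-n}(K)$. Let $h$ generate $H_2(H)$, and define $\tf_i$ by $\scal{c_1(\tf_i)}{h}=n-2i$. Then
\begin{equation}\label{eq:handle}
F^+_{H,\tf_i}(\mathbf 1)\neq0\qquad\text{for }\nu^+(\mK)\leq i\leq n/2.
\end{equation}
Indeed, $H$ is negative definite, so the map on $\HF^\infty$ is an isomorphism, of degree $(n-(n-2i)^2)/4n$. In the given range we have $V_i(\mK)=V_{n-i}(\mK)=0$. By the Ni--Wu formula \cite[Proposition 1.6]{NW}, this degree is then the correction term of the target, that is, the degree of the bottom of its tower.

The proof below modifies that of \cite{MMP}. We apply \eqref{eq:relation} after attaching the 2-handle, and transfer its conclusion back to $X$. We can then iterate, as Fintushel and Stern do for spheres \cite{FS}.

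\begin{proof}[Proof of Theorem~\ref{thm:adj}]
Since $b_2^+(X)>1$, there is a closed surface $T\subset X^\circ$ with $[T]^2>0$ and $[T]\cdot[\Sigma]=0$. By adding tubes, we arrange that $T$ is disjoint from $\Sigma$ and that $H_1(T)\to H_1(X)$ is onto. Let $X_1$ be a tubular neighborhood of $T$, and let $C$ be its complement in $X^\circ$. The boundary of $X_1$ is an admissible cut, and $C$ is a cobordism from $\partial X_1$ to $S^3$ containing $\Sigma$.

Choose $a$ with $\Phi_{X,\s}(a)=\mathbf 1$, multiplying by a power of $U$ if necessary, and represent $a$ on $X_1$. Let $\theta\in\HF^+(\partial X_1)$ be a lift of the class $F^-_{X_1^\circ,\s}(a\otimes1)\in\HF^-_{\mathrm{red}}(\partial X_1)$. Put $\s'=\s+\PD[\Sigma]$. This agrees with $\s$ on $X_1$, so the definition of the mixed invariant gives
\[
F^+_{C,\s}(\theta)=\mathbf 1,\qquad F^+_{C,\s'}(\xi\otimes\theta)=\Phi_{X,\s'}(\xi a)
\]
for every $\xi\in\F_2[U]\otimes\Lambda^*H_1(\Sigma)$.

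Suppose that \eqref{eq:adj} fails. Its left side is even, so we can write
\[
\scal{c_1(\s)}{[\Sigma]}+[\Sigma]^2=2g+2i,\qquad i\geq\nu^+(\mK).
\]
Take $n=2i+1$ and attach $H$ to $C$. Cap off $\Sigma$ with the core of the handle to get a closed surface $S$ of genus $g$, in the class $[\Sigma]+h$. For $\tf=\s\#\tf_i$ we have
\[
\scal{c_1(\tf)}{[S]}+[S]^2=(2g+2i)+(n-2i)-n=2g.
\]
The structure $\tf+\PD[S]$ restricts to $\s'$ on $C$; call its restriction to $H$ by $\tf'$. By \eqref{eq:handle}, \eqref{eq:relation} and the composition law along $S^3$,
\[
0\neq F^+_{H,\tf_i}(\mathbf 1)=F^+_{C\cup H,\tf}(\theta)=F^+_{C\cup H,\tf+\PD[S]}(\xi\otimes\theta)=F^+_{H,\tf'}\bigl(\Phi_{X,\s'}(\xi a)\bigr).
\]
Therefore $\s'$ is basic, which proves the first assertion.

In case (a), replacing $\s$ by $\s'$ increases the left side of \eqref{eq:adj} by $2[\Sigma]^2\geq0$. So if \eqref{eq:adj} fails for $\s$, it also fails for $\s'$, and by induction $\s+k\PD[\Sigma]$ is basic for all $k\geq0$. These structures are distinct, which contradicts finiteness.

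In case (b), a failure of \eqref{eq:adj} would give
\[
d(\s')-d(\s)=\scal{c_1(\s)}{[\Sigma]}+[\Sigma]^2\geq2g+2\nu^+(\mK)>0,
\]
contradicting maximality.
\end{proof}

\begin{example}
The left-handed trefoil bounds an essential disk of square zero in the punctured K3 surface \cite[Section 2]{MMP}. Here $c_1(\s)=0$ and $\nu^+(\mK)=1$. Thus \eqref{eq:adj} is sharp in the newly covered case $g=0$.
\end{example}

\begin{remark}\label{rem:simple}
Suppose that $b_1(X)=0$ and that $X$ has a basic structure of positive formal dimension. By the blow-up formula \cite{OS4}, $X\#\bCP$ has a basic structure whose Chern class evaluates to $3$ on the exceptional class $E$. A genus one surface in the class $E$, with unknotted boundary, then violates \eqref{eq:adj}. So if \eqref{eq:adj} held for all surfaces of positive genus and all basic structures, every manifold with $b_1=0$ and $b_2^+>1$ would be of Ozsv\'ath--Szab\'o simple type.
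\end{remark}

\section{Open problems}\label{sec:open}

Both of our constructions use the fundamental group. In Theorem~\ref{thm:definite} it allows a definite manifold to have a cover with non-trivial Seiberg--Witten invariants. In Theorem~\ref{thm:general} it lets us move a slice disk into a Stein domain for either orientation. Neither argument addresses the following question.

\begin{question}
Is there a simply connected, indefinite, closed four-manifold in which some knot is not slice? Can it be homeomorphic to one in which every knot is slice?
\end{question}

Theorems~\ref{thm:extreme} and~\ref{thm:solvable} leave out only the knots that have $\varepsilon=0$ and are $(n)$-solvable for all $n$. Slice knots must be left out, but we do not know about the others.

\begin{question}
Does every knot that is not slice in $S^4$ distinguish some exotic pair of closed four-manifolds? In Theorem~\ref{thm:extreme}, can $X'$ be chosen to have the same slice knots as $S^4$?
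\end{question}

\begin{thebibliography}{99}

\bibitem{AY} S.~Akbulut and K.~Yasui, \emph{Cork twisting exotic Stein 4-manifolds}, J. Differential Geom. 93 (2013), 1--36.

\bibitem{Bar} D.~Baraglia, \emph{On the slice genus of quasipositive knots in indefinite 4-manifolds}, arXiv:2204.09886.

\bibitem{Bay} R.~\.{I}.~Baykur, \emph{Exotic $S^2\times S^2$ candidates that are just fake}, arXiv:2610.04634.

\bibitem{CFHH} T.~Cochran, B.~Franklin, M.~Hedden and P.~Horn, \emph{Knot concordance and homology cobordism}, Proc. Amer. Math. Soc. 141 (2013), 2193--2208.

\bibitem{CHL} T.~Cochran, S.~Harvey and C.~Leidy, \emph{Primary decomposition and the fractal nature of knot concordance}, Math. Ann. 351 (2011), 443--508.

\bibitem{COT} T.~Cochran, K.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003), 433--519.

\bibitem{Dav} M.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

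\bibitem{DHHRS} M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman and N.~Sunukjian, \emph{Exotic aspherical 4-manifolds}, arXiv:2411.19400.

\bibitem{FS} R.~Fintushel and R.~Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.

\bibitem{Fre} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{Gil} P.~Gilmer, \emph{Configurations of surfaces in 4-manifolds}, Trans. Amer. Math. Soc. 264 (1981), 353--380.

\bibitem{Gom} R.~Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.

\bibitem{HP} K.~Hayden and L.~Piccirillo, \emph{The trace embedding lemma and spinelessness}, arXiv:1912.13021.

\bibitem{HR} M.~Hedden and K.~Raoux, \emph{Knot Floer homology and relative adjunction inequalities}, arXiv:2009.05462.

\bibitem{Hom} J.~Hom, \emph{Bordered Heegaard Floer homology and the tau-invariant of cable knots}, J. Topol. 7 (2014), 287--326.

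\bibitem{HW} J.~Hom and Z.~Wu, \emph{Four-ball genus bounds and a refinement of the Ozsv\'ath--Szab\'o tau invariant}, J. Symplectic Geom. 14 (2016), 305--323.

\bibitem{Hom4} \emph{Homotopy four-spheres, projective planes and circle surgery}, preprint, arXiv:2612.08655.

\bibitem{IMT} N.~Iida, A.~Mukherjee and M.~Taniguchi, \emph{An adjunction inequality for the Bauer--Furuta type invariants, with applications to sliceness and 4-manifold topology}, arXiv:2102.02076.

\bibitem{Lev} A.~S.~Levine, \emph{Nonsurjective satellite operators and piecewise-linear concordance}, Forum Math. Sigma 4 (2016), e34.

\bibitem{LP} T.~Lidman and L.~Piccirillo, \emph{Distinguishing closed 4-manifolds by slicing}, arXiv:2505.14387.

\bibitem{Lit} R.~Litherland, \emph{Signatures of iterated torus knots}, Lecture Notes in Math. 722, Springer, 1979, 71--84.

\bibitem{Man} C.~Manolescu, \emph{From knots to four-manifolds}, arXiv:2601.05425.

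\bibitem{MMP} C.~Manolescu, M.~Marengon and L.~Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, Math. Ann. 390 (2024), 1481--1506.

\bibitem{Mur} K.~Murasugi, \emph{On a certain numerical invariant of link types}, Trans. Amer. Math. Soc. 117 (1965), 387--422.

\bibitem{NW} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. 706 (2015), 1--17.

\bibitem{Nor} R.~Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. 7 (1969), 143--147.

\bibitem{OSThom} P.~Ozsv\'ath and Z.~Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. 151 (2000), 93--124.

\bibitem{OSsymp} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangle invariants and the topology of symplectic four-manifolds}, Duke Math. J. 121 (2004), 1--34.

\bibitem{OS4} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006), 326--400.

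\bibitem{PW} I.~Petkova and B.~Wong, \emph{Twisted Mazur pattern satellite knots and bordered Floer theory}, arXiv:2005.12795.

\bibitem{Pla} O.~Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004), 547--561.

\bibitem{Rob} R.~Robertello, \emph{An invariant of knot cobordism}, Comm. Pure Appl. Math. 18 (1965), 543--555.

\bibitem{SS} A.~Stipsicz and Z.~Szab\'o, \emph{Definite four-manifolds with exotic smooth structures}, arXiv:2310.16156.

\bibitem{Suz} S.~Suzuki, \emph{Local knots of 2-spheres in 4-manifolds}, Proc. Japan Acad. 45 (1969), 34--38.

\bibitem{Vir} O.~Viro, \emph{Link types in codimension-2 with boundary}, Uspehi Mat. Nauk 30 (1975), 231--232.

\bibitem{Wue} B.~J.~Wuebben, \emph{Toward an exotic $S^2\times S^2$ and an exotic $\CP\#\bCP$}, arXiv:2608.17267.

\bibitem{Yas} A.~Yasuhara, \emph{$(2,15)$-torus knot is not slice in $\CP$}, Proc. Japan Acad. Ser. A 67 (1991), 353--355.

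\bibitem{Zem} I.~Zemke, \emph{Link cobordisms and absolute gradings on link Floer homology}, Quantum Topol. 10 (2019), 207--323.

\end{thebibliography}

\end{document}
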